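# The Adaptive Complexity of Finding a Stationary Point in Fixed Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many rounds of $Q$ parallel queries are needed to find an $\varepsilon$-stationary point of a function on $\mathbb R^d$ with Lipschitz $p$-th derivatives. Zhou, Han, Takeda and Sugiyama proved the optimal bound $\Omega(\varepsilon^{-(p+1)/p})$ for $Q=\mathrm{poly}(d)$ and $d=\widetilde\Omega(\varepsilon^{-(2p+2)/p})$.

We prove the same bound in every dimension $d>3+3/p$, and for $Q=2^{O(d)}$. This range of $Q$ is optimal. In particular, gradient descent is optimal among all randomized algorithms already in $\mathbb R^7$. In $\mathbb R^6$ it is optimal up to a factor $(\log\log(1/\varepsilon))^4$.

We also show that six is the critical dimension. For $d\le5$, a randomized algorithm finds an $\varepsilon$-stationary point of a function with Lipschitz gradient in $O(\varepsilon^{-2+c})$ queries, for an absolute constant $c>0$.

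## 1 Introduction

Let $f:\mathbb R^d\to\mathbb R$ be bounded below and have Lipschitz $p$-th derivatives. A point $x$ is *$\varepsilon$-stationary* if
$$\|\nabla f(x)\|\le\varepsilon .$$
Gradient descent ($p=1$) and $p$-th order regularization (Birgin et al., 2017) find such a point in $O(\varepsilon^{-(p+1)/p})$ sequential steps. Carmon et al. (2020) showed that no randomized algorithm does better when $d=\widetilde\Omega(\varepsilon^{-(2p+2)/p})$. Zhou et al. (2025) proved that, in this regime, $\mathrm{poly}(d)$ parallel queries per round do not help. They left smaller dimensions open.

Much less is known when $d$ is fixed. For $p=1$, the query complexity is $\Theta(\log(1/\varepsilon))$ on the line (Chewi et al., 2023), and the deterministic complexity is $\Theta(1/\varepsilon)$ in the plane (Hollender and Zampetakis, 2023). The latter authors ask what happens for $d\ge3$. Trapping algorithms use $O(\varepsilon^{-(d-1)})$ queries there (Hollender and Zampetakis, 2023; Zhou et al., 2026), which does not beat gradient descent. We know of no earlier lower bound above $1/\varepsilon$ in fixed dimension for algorithms that see function values. In the recent comparison tables of Zhou et al. (2026), the randomized bound $\Omega(\varepsilon^{-(p+1)/p})$ still requires $d\gtrsim\varepsilon^{-(2p+2)/p}$. On the cube $[0,1]^d$, moreover, gradient descent is suboptimal in every fixed dimension (Vavasis, 1993; Bubeck and Mikulincer, 2020). We therefore ask:

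> *In which dimensions, and against how much parallelism, are the classical sequential methods optimal on $\mathbb R^d$?*

### 1.1 Our results

Throughout, $d_p:=3(p+1)/p$.

| Setting | Queries per round | Rounds | Reference |
|---|---|---|---|
| $d=\widetilde\Omega(\varepsilon^{-(2p+2)/p})$ | $1$ | $\Omega(\varepsilon^{-(p+1)/p})$ | Carmon et al. (2020) |
| $d=\widetilde\Omega(\varepsilon^{-(2p+2)/p})$ | $\mathrm{poly}(d)$ | $\Omega(\varepsilon^{-(p+1)/p})$ | Zhou et al. (2025) |
| $d>d_p$ | $Q$ | $\Omega(\varepsilon^{-(p+1)/p}Q^{-d_p/d})$ | Theorem 3 |
| any $d$ | $Q$ | $O(\varepsilon^{-(p+1)/p}Q^{-d_p/(3d)}+\varepsilon^{-(p+1)/(2p)})$ | Theorem 7 |
| $p=1$, $d=6$ | $O(1)$ | $\Omega(\varepsilon^{-2}/(\log\log\frac1\varepsilon)^4)$ | Theorem 3 |
| $p=1$, $d\le5$ | $1$ | $O(\varepsilon^{-2+c})$ | Theorem 8 |

**Lower bounds in fixed dimension.**

**Theorem 1 (informal, see Theorems 3 and 7).** *Let $d>d_p$. The adaptive complexity is $\Theta(\varepsilon^{-(p+1)/p})$ if and only if $\log Q=O(d)$.*

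The condition $d>d_p$ means $d\ge7$ for $p=1$, $d\ge5$ for $p=2,3$, and $d\ge4$ for $p\ge4$. Against $\varepsilon^{-\Theta(1)}$ queries per round, dimension of order $\log(1/\varepsilon)$ is necessary and sufficient for the lower bound.

**The critical dimension for gradient descent.**

**Theorem 2 (informal, see Theorems 3 and 8).** *For $p=1$ and fixed $d$, the randomized query complexity is $\varepsilon^{-2+o(1)}$ if and only if $d\ge6$.*

### 1.2 Technical overview

**Nested rooms instead of new directions.** Chain constructions spend a new direction on each round, so their dimension must grow. We instead treat one coordinate $t$ as time and dig a trench along a random curve. The function decreases with $t$ at the bottom of the trench and increases with $t$ outside it. Trenches go back to Vavasis (1993), and Bubeck and Mikulincer (2020) combined them with unpredictable walks. The difficulty is that smoothness forces a deep trench to be wide, and a wide trench can be followed with long steps.

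We let the trench widen into a *room* whose floor is flat in the remaining coordinates. In that floor we dig a shallower, narrower trench, and recurse. The trench leaves each room through a small exit at a random place and time. Searching for the exit costs as much as following the finest trench, and so does guessing the location of the next room. Only a summable fraction of time is spent on transitions at each level, so the recursion loses just a constant factor.

**Why this fails in dimension five.** If cheap local search makes little progress, nearby sublevel sets must have large volume. If random sampling makes little progress, they must have small volume. For $d\le5$, a multiscale search turns these two constraints into a contradiction. It builds on sampling followed by descent (Aldous, 1983), on "go with the winners" (Aldous and Vazirani, 1994), and on the notion of reachability of Hollender and Zampetakis (2023).

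## 2 Preliminaries

**Function class.** We consider $f\in C^p(\mathbb R^d)$ with $f(0)-\inf f\le\Delta$ and $\nabla^pf$ being $L_p$-Lipschitz in operator norm. For smooth $f$, the latter is equivalent to bounding all $(p+1)$-th directional derivatives by $L_p$. Put
$$T:=\Delta L_p^{1/p}\varepsilon^{-(p+1)/p}.$$
Replacing $f(x)$ by $f(\sigma x)/(\varepsilon\sigma)$, with $\sigma=(\varepsilon/L_p)^{1/p}$, reduces the problem to $L_p=\varepsilon=1$ and $\Delta=T$. We assume $T\ge16$.

**Oracle.** In the lower bound, a query returns the value and the derivatives of all orders. The upper bounds use the value and the first $p$ derivatives.

**Adaptive algorithm class.** In each round, an algorithm submits at most $Q$ queries, chosen from earlier answers and its random seed. After the last round it outputs any point. It *succeeds* if that point is $\varepsilon$-stationary.

**Notion of complexity.** The adaptive complexity is the least number of rounds that gives success probability at least $1/2$ on every function in the class. By Markov's inequality, our lower bounds also apply to the criterion $\mathbb E\|\nabla f(x)\|\le\varepsilon$ of Zhou et al. (2025).

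## 3 Lower bounds for $p$-th order methods

**Theorem 3.** *For each $p\ge1$ there is $c_p>0$ with the following property. Let $d\ge d_p$ and $Q\ge1$. Put $\Lambda=1$ if $d>d_p$, and $\Lambda=(\log\log T)^4$ if $d=d_p$. There is a distribution on $C^\infty$ functions in the class on which every randomized algorithm with at most*
$$\frac{c_p\,T}{\Lambda\,Q^{d_p/d}}-1$$
*rounds succeeds with probability at most $2^{-d}$.*

### 3.1 Hard functions and their properties

Write $n=d-1\ge3$, $x=(t,y)\in\mathbb R\times\mathbb R^n$, and $y=(y_1,y')\in\mathbb R\times\mathbb R^{n-1}$.

**Scales.** Let $K_0$ be a large absolute constant, and let $C_1$ be large depending on $p$. Set
$$K=K_0Q^{1/n},\qquad s=C_1\Lambda Q^{d_p/d},\qquad N_0=1,$$
and for $j\ge0$,
$$X_j=KN_j^{1/n},\qquad B_j=\lceil(4X_j)^{n/(n-2)}\rceil,\qquad N_{j+1}=B_jN_j,$$
$$\ell_j=\frac{sN_j}{(j+1)^2},\qquad S_j=\frac{\ell_j}{X_j^{n/d}},\qquad R_j=\frac{\ell_j}{X_j},\qquad w_j=\frac{\ell_j}{X_j^{2n/d}}.$$
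The following relations are verified in Appendix A.1.

**Lemma 4 (Scales).** *Whenever $N_j\le T$:*

*(a) $w_j\le R_j\le S_j\le\ell_j/20$, $\;w_jS_j^{n-1}=R_j^n$, and $w_j^n=X_j^{-n}\ell_jS_j^{n-1}$.*

*(b) $R_{j+1}\ge X_{j+1}R_j\ge\ell_j$, $\;w_{j+1}>w_j$, and $w_j^n\le X_{j+1}^{-n}w_{j+1}R_{j+1}^{n-1}$.*

*(c) $w_j^{p+1}\ge sN_{j+1}$ and $w_j\ge2$.*

**Bumps.** Fix a $C^\infty$ function $\theta$ with $\theta=0$ on $(-\infty,0]$, $\theta'>0$ on $(0,1)$, and $\theta(u)+\theta(1-u)=1$. Let $h(u)=\int_0^u\theta$, so that $h(u)=u-\frac12$ for $u\ge1$. Define
$$Z(\alpha,\beta)=\{y:|y_1|\le\alpha,\ \|y'\|\le\beta\},\qquad
\chi_{\alpha,\beta}(y)=\theta\Big(2-\frac{|y_1|}\alpha\Big)\,\theta\Big(2-\frac{\|y'\|}\beta\Big).$$
This bump equals $1$ on $Z(\alpha,\beta)$ and is supported on $Z(2\alpha,2\beta)$.

The *well* is a moving bump $\omega(t,y)=\chi_{r(t),r(t)}(y-\gamma(t))$. Its motion is divided into phases. To *move* a parameter from $v$ to $v'$ in a phase of length $\ell$ means to set it to $v+\theta(t'/\ell)(v'-v)$, where $t'$ is the time elapsed in the phase. Parameters that are not mentioned stay fixed. All random choices are independent, and each is drawn at the start of the phase that first uses it.

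**Rooms.** A room of level $j$ starts and ends with $r=w_j$. Its *center* $c$ and its *exit* are the initial and final values of $\gamma$.

A room of level $0$, or *leaf*, is one phase of length $\ell_0$. It moves $\gamma$ to a uniform point of $c+Z(\ell_0,\ell_0)$.

A room $u$ of level $j\ge1$ has a *wall* $\Omega_u(t,y)$ and consists of the steps below. We abbreviate $(w,R,S,\ell)=(w_j,R_j,S_j,\ell_j)$. Each step other than Step 2 is one phase of length $\ell$. In Steps 1–6, $\Omega_u=\chi_{\alpha,\beta}(y-c)$.

1. Move $(\alpha,\beta)$ from $(w,w)$ to $(20R,20R)$, and move $r$ to $w_{j-1}$.
2. For $k=1,\dots,B_{j-1}$, move $\gamma$ to $c+c_k$ in a phase of length $\ell_{j-1}$, and then run a room of level $j-1$, the $k$-th *child*. Here $c_k$ is a sum of $k$ independent uniform increments in $[-\ell_{j-1}/\sqrt n,\ell_{j-1}/\sqrt n]^n$, with each coordinate folded by reflection into $[-R/\sqrt n,R/\sqrt n]$. One new increment is drawn for each $k$.
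3. Move $\gamma$ to $c+\xi$, with $\xi$ uniform in $Z(w,R)$.
4. Move $\alpha$ to $20w$.
5. Move $\beta$ to $20S$.
6. Move $\gamma$ to $c+\zeta$, with $\zeta$ uniform in $Z(w,S)$.
7. Draw $\tau$ uniformly from $[0,\ell]$. With $\lambda=1$ and $e_1$ the first basis vector of $\mathbb R^n$, set
$$\gamma=c+\zeta+w\,h\Big(\frac{2\ell\,\theta(t'/\ell)-\tau}{w}\Big)e_1,$$
$$\Omega_u=1-\big(1-\lambda\chi_{20w,20S}(y-c)\big)\big(1-\chi_{2w,2w}(y-\gamma)\big).$$
We call these two bumps the *slab* and the *escort*.
8. Move $\lambda$ to $0$.
9. With $\Omega_u=\chi_{\alpha,\alpha}(y-\gamma)$, move $\alpha$ from $2w$ to $w$, and move $r$ to $w$.

Such a room contains $N_j$ leaves, and its exit is $c+\zeta+(2\ell-\tau-w/2)e_1$.

**The function.** Let $M=c_1T/s$, where $c_1>0$ is small depending on $p$. We may assume $M\ge1$, since otherwise Theorem 3 is vacuous. Choose $J$ with $N_{J-1}\le M<N_J$.

The *root* has level $J$, has no wall, and is always open. In it, the well has radius $w_{J-1}$ and rests at $0$ until time $\ell_{J-1}$. The root then runs Step 2 with only $\lfloor M/N_{J-1}\rfloor$ children, finishing at a time $t_{\rm end}$. Afterwards the well rests forever. The total number $N$ of leaves lies in $[M/2,M]$. Put
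$$b(t)=-t+2h(t+1),\qquad D(t)=w_{J-1}+2h(t+1)-2h(t-t_{\rm end}),$$
$$G(t,y)=h\big(\|y\|-1-40h(t)\big),$$
and define
$$f(t,y)=b(t)+G(t,y)-a(t)\,\omega(t,y)-\sum_uA_u\Omega_u(t,y),\qquad a(t)=D(t)-\sum_uA_u .$$
The sums run over the rooms with a wall that are open at time $t$. When a room $u$ of level $j$ opens, the constant $A_u$ is chosen so that $a$ drops to $w_j$. The schedule, the widths and the weights are all deterministic. Only positions are random.

**Lemma 5 (Smoothness, boundedness and large gradient).** *The function $f$ is $C^\infty$ and satisfies:*

*(a) its $(p+1)$-th directional derivatives are $O_p(1)$;*

*(b) $f(0)-\inf f=O(sN)$;*

*(c) $\|\nabla f(t,y)\|\ge c_0$ for $t\le t_{\rm end}$, and $\|\nabla(b+G)(t,y)\|\ge c_0$ for $t>t_{\rm end}$.*

*Here $c_0>0$ is absolute, and no constant depends on $d$ or $Q$.*

The proof is in Appendix A.2.

### 3.2 Characterization of the output

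Let $t_1<\dots<t_N$ be the times at which the leaves end, and put $t_{N+1}=\infty$. For $x=(t,y)$ let $\iota(x)=\min\{m:t\le t_m\}$. Let $\mathcal F_i$ be generated by the random choices of the phases that start before $t_i$. It determines all oracle answers at points with $t\le t_i$.

For $t>t_i$, define a *prediction* $f_i$ by deleting from the formula for $f$ the well, the escorts, and the walls of all rooms that do not contain leaf $i$. Thus a remaining wall is replaced by $\lambda$ times its slab in Steps 7–8, and by $0$ in Step 9. The function $f_i$ is smooth and $\mathcal F_i$-measurable. Let $H_i$ be the set of points with $t>t_i$ at which $f$ and $f_i$ give different oracle answers.

**Lemma 6 (A query skips few leaves).** *There is an absolute constant $C$, independent of $K_0$, such that for all $1\le i\le N$ and all $x=(t,y)$ with $t>t_i$,*
$$(\iota(x)-i-1)\;\mathbb P(x\in H_i\mid\mathcal F_i)\le(C/K)^n .$$

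The proof is in Appendix A.3. We combine the lemma with a simulation by truncated oracles, a device familiar from Nemirovski (1994) and Carmon et al. (2020).

**Proof of Theorem 3.** Fix the seed of the algorithm, and treat its output as one extra round with a single query. Define a progress counter, initially $1$. If its value is $i\le N$ and the next batch is $\mathcal Q$, its new value is
$$\max\big(\{i+1\}\cup\{\iota(x):x\in\mathcal Q\cap H_i\}\big).$$
For $t>t_{\rm end}$ we have $f_i=b+G$. By Lemma 5(c), a $(c_0/2)$-stationary point therefore lies in every $H_i$ and has $\iota=N+1$. So the counter reaches $N+1$ in every successful run.

For each $i\le N$ we construct an $\mathcal F_i$-measurable batch $\mathcal Q_i$ by simulating the algorithm and its counter. While the counter is $i'<i$, treat queries with $t\le t_i$ exactly. Answer the others using $f_{i'}$, and regard them as outside $H_{i'}$. If the simulated counter lands on $i$, let $\mathcal Q_i$ be the next batch. Otherwise let $\mathcal Q_i$ be empty.

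If the true counter lands on $i$, no earlier query with $t>t_i$ lay in the set $H_{i'}$ of its round. The simulation is then exact, and $\mathcal Q_i$ is the true next batch. The counter takes each value at most once. Hence success within $k$ rounds, counting the extra one, implies $N\le k+Y$, where
$$Y=\sum_{i=1}^N\ \sum_{x\in\mathcal Q_i\cap H_i}(\iota(x)-i-1).$$
By Lemma 6, $\mathbb EY\le NQ(C/K)^n=N(C/K_0)^n\le2^{-d-1}N$. For $k\le N/2$, the success probability is thus at most $\mathbb P(Y\ge N/2)\le2^{-d}$.

By Lemma 5, the parameter $\Delta L_p^{1/p}\varepsilon^{-(p+1)/p}$ of this instance, with $\varepsilon=c_0/2$, is $O_p(sN)$. This is at most $T$ for small $c_1$. Rescaling and the bound $N/2\ge c_1T/(4s)$ finish the proof. ∎

## 4 Upper bounds

In this section $L_p=\varepsilon=1$ and $\Delta=T$, and "stationary" means $1$-stationary.

### 4.1 Superexponential batches help

**Theorem 7.** *For all $p,d,Q$, a deterministic algorithm succeeds in $O\big(TQ^{-d_p/(3d)}+\sqrt T\big)$ rounds.*

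**Proof.** We iterate the warm start of Vavasis (1993). Let $P_x$ be the Taylor polynomial of degree $p$ at $x$. A *local step* moves to a minimizer $z$ of $P_x(z)+\frac12\|z-x\|$ over $\|z-x\|\le\frac12$. If $z$ is interior, then $\|\nabla P_x(z)\|\le\frac12$, so $z$ is stationary. Otherwise $f(z)\le f(x)-\frac14+\frac18$.

Let $m=\lfloor\min\{\sqrt T,(Q^{1/d}/9)^{(p+1)/p}\}\rfloor$. If $m=0$, then $8T+1$ local steps give the claim. Otherwise put $\delta=(m/16)^{1/(p+1)}$, and query a maximal $\delta$-separated set containing $x$ in the ball of radius $m$ about $x$. It has at most $(1+2m/\delta)^d\le Q$ points. Their Taylor polynomials determine $f$ on the ball up to error $m/32$.

If some point has estimated value at most $f(x)-m/8$, move there and repeat. This happens $O(T/m)$ times. Otherwise $f>f(x)-m/4$ on the ball. The next $2m$ local steps stay in the ball, so one of them finds a stationary point. The total is $O(T/m+m)$ rounds. ∎

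### 4.2 Beating gradient descent in dimension five

**Theorem 8.** *There is an absolute constant $c>0$ such that, for $p=1$ and $d\le5$, a randomized algorithm finds a stationary point with $O(T^{1-c})$ expected queries.*

By adding dummy coordinates, we may take $d=5$. Define the *gain*
$$\Gamma(z,y)=f(z)-f(y)-\tfrac14\|z-y\|.$$
It satisfies $\Gamma(z,y)\ge\Gamma(z,z')+\Gamma(z',y)$. A gradient step of unit length from a non-stationary point has gain at least $1/4$.

A *probe* is a randomized query procedure started at a point $z$. The *reward* of a set of queries is $T$ if it contains a stationary point, and its largest gain from $z$ otherwise. Appendix B describes a bounded number of types of probe. Each type has a bounded number of parameters, all powers of two in $[T^{-2},T^2]$. Allowing all parameter values gives a list of $(\log T)^{O(1)}$ probes that depends only on $T$.

**Algorithm.** Start at $z=0$, and repeat the following until a stationary point has been queried.

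1. Query $z$ and the end of the unit gradient step from $z$.
2. Pick a uniformly random probe from the list. With probability $2^{-k-1}$, for $0\le k\le\log_2T$, run it from $z$ for at most $2^k$ queries. With the remaining probability, skip it.
3. Move to the point of largest gain queried in this iteration.

Call a non-stationary point $z$ *$c$-hard* if an iteration from $z$ has expected reward at most $T^c$.

**Lemma 9 (Few hard points).** *There is $c>0$ such that, for all large $T$ and all $f$ in the class, every trajectory of the algorithm contains at most $T^{1-c}$ points that are $c$-hard.*

The proof is in Appendix B.

**Proof of Theorem 8.** The rewards of a run are nonnegative and sum to at most $2T$. So the expected number of iterations from non-stationary points that are not $c$-hard is at most $2T^{1-c}$. Lemma 9 bounds the number of hard ones. Each iteration costs $O(\log T)$ queries in conditional expectation, and decreasing $c$ absorbs this factor. ∎

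## 5 Conclusions and future work

The classical rates are optimal in every dimension $d>3+3/p$, and they remain optimal exactly as long as $\log Q=O(d)$. For Lipschitz gradients, the exponent $2$ is first attained in dimension six.

Several questions remain. Theorems 3 and 7 differ by a factor of three in the exponent of $Q$. We do not know whether the iterated logarithm at $d=d_p$ is necessary, or whether $d_p$ is the exact threshold for $p\ge2$. Our proof gives no explicit value of $c$ in Theorem 8, and the true exponents for $d=3,4,5$ are open.

## References

- D. Aldous. Minimization algorithms and random walk on the $d$-cube. *Annals of Probability*, 1983.
- D. Aldous and U. Vazirani. "Go with the winners" algorithms. *FOCS*, 1994.
- E. Birgin, J. Gardenghi, J. Martínez, S. Santos and Ph. Toint. Worst-case evaluation complexity for unconstrained nonlinear optimization using high-order regularized models. *Mathematical Programming*, 2017.
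- S. Bubeck and D. Mikulincer. How to trap a gradient flow. *COLT*, 2020.
- Y. Carmon, J. Duchi, O. Hinder and A. Sidford. Lower bounds for finding stationary points I. *Mathematical Programming*, 2020.
- S. Chewi, S. Bubeck and A. Salim. On the complexity of finding stationary points of smooth functions in one dimension. *ALT*, 2023.
- A. Hollender and M. Zampetakis. The computational complexity of finding stationary points in non-convex optimization. *COLT*, 2023.
- A. Nemirovski. On parallel complexity of nonsmooth convex optimization. *Journal of Complexity*, 1994.
- S. Vavasis. Black-box complexity of local minimization. *SIAM Journal on Optimization*, 1993.
- H. Zhou, A. Han, A. Takeda and M. Sugiyama. The adaptive complexity of finding a stationary point. *COLT*, 2025. arXiv:2505.09045.
- H. Zhou, M. Sugiyama and T. Suzuki. Finding stationary points under higher-order smoothness: trapping algorithms and first-order lower bounds. arXiv:2610.02791, 2026.

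## Appendix A. Missing proofs in Section 3

### A.1 Proof of Lemma 4

Part (a) follows by substitution, using $d=n+1$ and $X_j\ge K_0$.

For (b), note that $X_{j+1}=B_j^{1/n}X_j$ and
$$R_{j+1}/R_j\ge\tfrac14B_j^{1-1/n}=\tfrac14B_j^{(n-2)/n}B_j^{1/n}\ge X_{j+1}.$$
Write $w_j=R_jX_j^{-\mu}$ with $\mu=(n-1)/d\in(0,1)$. Then $w_{j+1}\ge R_j>w_j$. Since $B_j\le128X_j^{n/(n-2)}$, we have $X_{j+1}\le6X_j^2\le X_j^n$. Therefore
$$\frac{w_j^n}{w_{j+1}R_{j+1}^{n-1}}=\Big(\frac{R_j}{R_{j+1}}\Big)^n\Big(\frac{X_{j+1}}{X_j^n}\Big)^{\mu}\le X_{j+1}^{-n}.$$

For (c), put $q=1/(p+1)$. The hypothesis $d\ge d_p$ says that $\sigma:=1-q-3/d\ge0$, or equivalently $q/(n-2)\le1/d$. Hence $B_j^q\le12X_j^{n/d}$, and
$$\frac{(sN_{j+1})^q}{w_j}\le\frac{12(j+1)^2X_j^{3n/d}}{(sN_j)^{1-q}}\le\frac{12K_0^3\,(j+1)^2N_j^{-\sigma}}{(C_1\Lambda)^{1-q}}.$$
If $d>d_p$, then $\sigma$ is bounded below in terms of $p$, because $d$ is an integer. As $N_j\ge2^j$, the numerator is $O_p(1)$.

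If $d=d_p$, then $n\le5$, so $N_{j+1}\ge4N_j^{4/3}$. Thus $(j+1)^2=O((\log\log T)^2)=O(\Lambda^{1-q})$.

In both cases the ratio is at most $1$ for large $C_1$. Finally $w_j\ge s^q\ge2$. ∎

### A.2 Proof of Lemma 5

**Durations and weights.** The duration $E_j$ of a room of level $j$ satisfies $E_0=s$ and $E_j=B_{j-1}(E_{j-1}+\ell_{j-1})+8\ell_j$. Hence
$$E_j/N_j\le9s\sum_{i\ge0}(i+1)^{-2}\le15s,$$
and $t_{\rm end}=O(sN)$. The weight $a$ is nondecreasing except when a room opens, and the amount removed then is restored when that room closes. By induction, $a\ge r$ at all times and $A_u\ge0$. Since $b,G\ge0$, we get $f\ge-\sup D=-O(sN)$. Also $f(0)<0$, which proves (b).

Suppose the innermost open room, ignoring leaves, has level $j$. Then $r\ge w_{j-1}$, and Lemma 4(c) gives $a=O(sN_j)=O(w_{j-1}^{p+1})$. Consequently a room $u$ of level $j$ has $A_u=O(w_j^{p+1})$.

**Nesting.** By Lemma 4(a), the wall of a room of level $j$ is supported within distance $12\ell_j$ of its center. The same holds for the well during a leaf. Since $\|c_k\|\le R_{j+1}$ and $\ell_j\le R_{j+1}$, these supports lie in the interior of the set where the parent's wall equals $1$. The well lies in that interior throughout Steps 2–8 of the parent.

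In the root, the move to child $k$ starts no earlier than time $k\ell_{J-1}$. So for $t\ge\ell_{J-1}$ all bumps are supported in $\|y\|\le13t$, whereas $G=0$ on $\|y\|\le20t$.

Thus at any point at most one of the functions $G,\omega,\Omega_u$ fails to be locally constant. The only exceptions occur in the *concentric* phases: Steps 1 and 9, and $t\le\ell_{J-1}$. There two of them may vary, and they have a common center.

**Smoothness.** All parameters are flat at the ends of phases. A wall coincides with the well when its room opens and when it closes. At the start of Step 7, the escort lies in the interior of the set where the slab equals $1$. Hence $f$ is $C^\infty$.

In a phase of length $\ell$, positions and widths change by $O(\ell)$, so their $k$-th derivatives are $O_k(\ell^{1-k})$. The exception is Step 7, where the bound is $O_k(w_j^{1-k})$. In particular, all speeds are $O(1)$. Also $\lambda^{(k)}=O_k(\ell^{-k})$, and the $k$-th directional derivatives of the Euclidean norm at $v$ are $O_k(\|v\|^{1-k})$ in every dimension.

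By the chain rule, the $k$-th directional derivatives of a wall of level $j$ are $O_k(w_j^{-k})$. Those of the well are $O_k(w_{j-1}^{-k})$, with $j$ the innermost level as above. The bounds on $a$ and $A_u$, and the boundedness of the derivatives of $b,D,G$, now give (a).

**The gradient.** In a concentric phase with center $c$, each of $G$, $-a\omega$ and $-A_u\Omega_u$ that takes part is nondecreasing in both $|y_1-c_1|$ and $\|y'-c'\|$. So their spatial gradients cannot cancel. Together with nesting, this shows that every term $g$ of $f$ satisfies
$$\|\nabla_yg\|\le\|\nabla_yf\|\quad\text{everywhere.}\tag{1}$$

Let $t\le0$. If $\|y\|\le2$, then $\omega=1$ and $\partial_tf=-1$. Otherwise $\|\nabla_yf\|\ge\|\nabla_yG\|=1$.

Let $0\le t\le t_{\rm end}$. Then
$$\partial_tf=1-2\omega+\mathcal E,\qquad\mathcal E=\partial_tG-a\,\partial_t\omega-\sum_uA_u\partial_t\Omega_u .$$
Since speeds are bounded, $|\partial_tg|\le C\|\nabla_yg\|$ holds for $g=G$, for $g=\omega$, and for every wall outside Steps 7–8.

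In Step 8, $\partial_t\Omega_u\le0$. In Step 7, write $\chi^{\rm s}$ and $\chi^{\rm e}$ for the slab and the escort. If $\partial_t\Omega_u>0$, then $y$ lies on the leading side of the escort, so $y_1>\gamma_1+2w>c_1$. There $\partial_{y_1}\chi^{\rm s}\le0$, and hence
$$\partial_t\Omega_u=-\dot\gamma_1(1-\chi^{\rm s})\,\partial_{y_1}\chi^{\rm e}\le-\dot\gamma_1\,\partial_{y_1}\Omega_u\le C\|\nabla_y\Omega_u\|.$$
In both steps $\Omega_u$ is constant near the support of the well. By (1),
$$\mathcal E\ge-C\|\nabla_yf\|\ \text{ everywhere},\qquad|\mathcal E|\le C\|\nabla_yf\|\ \text{ where }\omega>0.$$

If $\omega\le\frac14$ or $\omega\ge\frac34$, it follows that $|\partial_tf|+C\|\nabla_yf\|\ge\frac12$. Otherwise both factors of $\omega$ are at least $\frac14$, and one is at most $\sqrt3/2$. Then $\|\nabla_y\omega\|\ge c'/r$ for an absolute $c'>0$, and (1) gives $\|\nabla_yf\|\ge c'a/r\ge c'$.

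Finally, for $t>t_{\rm end}$ we have $\partial_t(b+G)\ge1-40\|\nabla_yG\|$. This proves (c). ∎

### A.3 Proof of Lemma 6

Normalize volume on $\mathbb R^n$ so that $Z(\alpha,\beta)$ has volume $\alpha\beta^{n-1}$. A cube of side $1/\sqrt n$ then has volume at least $C^{-n}$. Here $C$ denotes absolute constants, and all probabilities are conditional on $\mathcal F_i$.

Put $g=\iota(x)-i-1$, the number of leaves that end strictly between $t_i$ and $t$. A *hit*, meaning $x\in H_i$, requires $y$ to lie in the support at time $t$ of a bump deleted from $f$.

Let $u$ be the lowest room that contains leaf $i$ and is still open at time $t$. Call its level $j+1$, and let leaf $i$ belong to its child $k_0$. That child has ended by time $t$.

**The walk.** A coordinate of a sum of $m\ge1$ fresh increments has a unimodal density bounded by $C\sqrt n/(\ell_j\sqrt m)$. Folding sums this density over two arithmetic progressions of step $4R_{j+1}/\sqrt n$. By unimodality, each sum is at most the maximum of the density plus the reciprocal of the step. So the center of child $k_0+m$ has density at most
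$$\rho_m=C^n\max\{(\ell_j\sqrt m)^{-n},\,R_{j+1}^{-n}\}.$$
For $1\le m\le B_j$, Lemma 4(b) and $n\ge3$ give
$$(m+1)N_j\cdot R_j^n\rho_m\le C^n\max\{m^{1-n/2}N_jX_j^{-n},\,N_{j+1}X_{j+1}^{-n}\}=(C/K)^n.\tag{2}$$

**The exit.** In a room of level $k\ge1$, the vector $\zeta-\tau e_1$ has density at most $2/(\ell_kS_k^{n-1})$. The displacement of a leaf obeys the same bound with $k=0$. By Lemma 4(a), for each of these vectors $v$ and every fixed $z$,
$$\mathbb P\big(v\in z+Z(Cw_k,Cw_k)\big)\le(C'/X_k)^n,\tag{3}$$
provided $v$ has not yet been drawn.

**Case 1: child $k_0+m$ is running, with $m\ge1$.** Here $g\le(m+1)N_j$. The deleted bumps are supported in the support of this child's wall, or of the well if $j=0$. Relative to the child's center, that set is independent of the center. Its volume is at most $C^nR_j^n$, because $w_jS_j^{n-1}=R_j^n$. Now apply (2).

**Case 2: the well is leaving the exit $e$ of child $k_0+m$, with $m\ge0$.** Then $\gamma=(1-\vartheta)e+\vartheta z$, where $z$ is the next target and $\vartheta$ is deterministic. This case covers the moves between children, Step 3 with $\vartheta<\frac12$, and the final rest in the root, where $\vartheta=0$. In Step 3 we also condition on $\xi$.

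Again $g\le(m+1)N_j$. If $j=m=0$, then $g=0$ and there is nothing to prove. Otherwise the displacement of $e$ from the child's center is independent of $\mathcal F_i$.

Only the well is deleted. Conditionally on the walk up to this child, the hit probability is at most $(C/X_j)^n$. For $\vartheta<\frac12$, this follows from (3) after conditioning on $z$. For $\vartheta\ge\frac12$, condition on $e$ instead: the next center $z$ has density at most $\rho_1=C^n\ell_j^{-n}$, and $w_j\le\ell_j/X_j$.

For $m=0$ this suffices, since $N_jX_j^{-n}=K^{-n}$. For $m\ge1$, a hit also confines the center of child $k_0+m$ to a fixed ball of radius $C\ell_j$. So the hit probability is at most $C^n\ell_j^n\rho_mX_j^{-n}=C^nR_j^n\rho_m$, and (2) applies.

**Case 3: $u$ is in Step 3 with $\vartheta\ge\frac12$, or in Steps 4–9.** Here $g\le N_{j+1}$, and only the well and the escort of $u$ are deleted. In Step 9 we count the wall as the escort.

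The position $\gamma$ is $\xi$ or $\zeta$ times a coefficient at least $\frac12$, plus an independent vector. By Lemma 4(b), the support of the well contains $y$ with probability at most
$$\frac{C^nw_j^n}{w_{j+1}R_{j+1}^{n-1}}\le(C/X_{j+1})^n.$$
While the argument of $h$ in Step 7 is at most $1$, the escort lies in the interior of the set where the slab equals $1$, and has no effect. Otherwise, and throughout Steps 8–9, $\gamma$ equals $\zeta-\tau e_1$ plus a vector determined by $t$ and $\mathcal F_i$. By (3), the escort causes a hit with probability at most $(C/X_{j+1})^n$. Since $N_{j+1}X_{j+1}^{-n}=K^{-n}$, the lemma follows. ∎

## Appendix B. Proof of Lemma 9

Suppose the lemma fails. Then there is a sequence of functions and trajectories, with $T\to\infty$ and $c\to0$, whose sets $P$ of $c$-hard points have size at least $T^{1-c}$. Along this sequence, write $A\lesssim B$ for $A\le T^{o(1)}B$, uniformly over the points under consideration. Call a subset of $P$ *large* if its size is $\gtrsim T$. We pass to large subsets only a bounded number of times.

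List $P$ in order as $z_1,z_2,\dots$. Then $\Gamma(z_i,z_k)\ge(k-i)/4$ for $i<k$. So $|P|\le4T+1$, and the polygon through $P$ has length at most $4T$. Hardness and the choice of budgets give:

**(H)** *If a probe from $z\in P$ earns reward at least $g$ with probability $\pi$ within $b$ queries, where $1\le b\le T/2$, then $\pi g\lesssim b$.*

When $\pi\gtrsim1$, Markov's inequality lets us take $b$ to be a bound on the expected cost. All costs used below are $\lesssim\sqrt T$.

### B.1 Useful tools

Write $x\approx v$ when $x$ is $v$ rounded down to a power of two. Let $\Xi=\{0.600,0.601,\dots,0.830\}$. The *scales* are the following numbers:

- the top scale $x_*\approx T^{1/10}$;
- the middle scales $x\approx x_*^\eta$, with $\eta\in\Xi$;
- the bottom scales $x'\approx x^\eta$, with $x$ a middle scale and $\eta\in\Xi$.

Let $\square_x(z)$ be the dyadic cube of side $x$ containing $z$, and let $k\square$ denote the concentric $k$-fold dilate of a cube. Put $L(z,H)=\{f\le f(z)+H\}$.

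By pigeonholing, there are a large set $P_0$ and powers of two $m_x$ such that
$$m_x\le|P\cap\square_x(z)|<2m_x\quad\text{for all }z\in P_0\text{ and all scales }x.$$
The numbers $m_x$ are nondecreasing in $x$. The polygon meets $O(T/x)$ cubes of side $x$, so $m_x\gtrsim x$. From now on, large sets are subsets of $P_0$.

**Lemma 10 (Followers).** *Let $U$ be large and $x$ a scale. For a large set of $z\in U$, the cube $\square_x(z)$ contains $\gtrsim m_x$ points $y\in U$ with $\Gamma(z,y)\gtrsim m_x$.*

**Proof.** At most $|P|/m_x$ cubes meet $P_0$. So half of $U$ lies in cubes with at least $m_x|U|/(2|P|)$ points of $U$. In each such cube, take $z$ from the first third of these points and $y$ from the last third. ∎

**Lemma 11 (Sublevel sets are small).** *Let $U$ be large and $x$ a scale. For a large set of $z\in U$ and all $0\le H\le x^2$,*
$$\operatorname{vol}\big(L(z,H)\cap3\square_x(z)\big)\lesssim m_x\max\{H,x\}^3.$$

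**Proof.** It suffices to treat powers of two $H\in[x,x^2]$. Cut $P$ into consecutive blocks of $40H$ points. The *anchor* of a block is the first point of the preceding block. Discard the first block, and every block for which the polygon from its anchor to its end is longer than $\kappa H$. This removes $O(H+T/\kappa)$ points. For a suitable $\kappa=T^{o(1)}$, at most $|U|/2$ points are removed over all $H$.

Consider a remaining block. For $z$ in it, every point of $L(z,H)\cap3\square_x(z)$ has gain at least $10H-H-5x/4\ge H$ from the anchor. It also lies within distance $(\kappa+5)H$ of the anchor. Apply (H) to the probe that queries one uniform point of a ball about the anchor. The union of these sets over the block then has volume $\lesssim H^4$.

Each point of space lies in $3\square_x(z)$ for only $O(m_x)$ points $z\in P_0$. There are $O(T/H)$ blocks, so the volumes sum to $\lesssim Tm_xH^3$ over the remaining $z\in U$. Markov's inequality and a union bound over $H$ finish the proof. ∎

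To *inspect* a dyadic cube of side $w$, query its center, and then query a minimizer over the closed cube of the linearization at the center. The linearization has error at most $w^2$. The cube is *flagged for $z$* if the minimum of the linearization is at most $f(z)+2w^2$.

Every cube that meets $L(z,w^2)$ is flagged. Conversely, a flagged cube contains a point of $L(z,3w^2)$ in its closure. By smoothness, half of the ball of radius $w$ about that point lies in $L(z,4w^2)$. These balls have bounded overlap, so:

**(F)** *The $w$-neighborhood of $\nu$ flagged cubes of side $w$ meets $L(z,4w^2)$ in volume $\Omega(\nu w^5)$.*

**Lemma 12 (Sublevel sets are not too small).** *For $z\in P$ and a power of two $w\in[1,T^{1/20}]$, the set $L(z,4w^2)$ has volume $\gtrsim w^7$ within distance $30w^2$ of $z$.*

**Proof.** By (H), applied to the probe that takes unit gradient steps, the first $20w^2$ such steps from $z$ meet no stationary point. Their cubes of side $w$ are flagged, consecutive ones touch or coincide, and the last point has gain at least $5w^2$.

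Consider the probe that explores touching flagged cubes by breadth-first search from $\square_w(z)$, restricted to cubes that meet the ball of radius $20w^2$ about $z$. It inspects the cube of that last point, and so earns reward at least $2w^2$. By (H), it must visit $\gtrsim w^2$ flagged cubes. Now apply (F). ∎

### B.2 A multiscale search

Say that $\mathrm{Fat}(r)$ *holds at scale $x$* if every large set has a large subset $U$ for which there is a power of two $w$ with
$$x^{r}\lesssim w^5\lesssim x^4,\qquad\operatorname{vol}\big(L(z,4w^2)\cap5\square_x(z)\big)\gtrsim m_xw^5\quad\text{for all }z\in U.$$

**Lemma 13 (Search).** *Let $(r,\eta)$ be $(3.49,\,0.755)$ or $(3.63,\,0.83)$, and let $x$ be the top scale or a middle scale. Suppose $\mathrm{Fat}(r)$ holds at the scales $x_k\approx x^{\eta-(k-1)/1000}$, for $k\ge1$, down to exponent $0.6$. Then every large set has a large subset of points $z$ with the following property. Given a set $W$ with*
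$$L(z,x^{1.4})\cap3\square_x(z)\subseteq W\subseteq3\square_x(z),$$
*a probe earns reward $\gtrsim m_x$ with probability $\gtrsim1$, at expected cost*
$$\lesssim\frac{\operatorname{vol}W}{m_x\,x^{r\eta}}+x^{0.995}.$$

**Proof.** Write $m_0=m_x$ and $m_k=m_{x_k}$. Apply $\mathrm{Fat}(r)$ at each scale $x_k$ in turn. We obtain a large set $U$, widths $w_k$, and powers of two $V_k\gtrsim m_kw_k^5$ such that
$$I_k(y):=L(y,4w_k^2)\cap5\square_{x_k}(y)$$
has volume at least $V_k$ for every $y\in U$.

Now apply Lemma 10, and then Lemma 11. Each resulting $z$ satisfies Lemma 11 and has a set $Y\subseteq U\cap\square_x(z)$ with $|Y|\gtrsim m_0$. All points of $Y$ have gain from $z$ at least some $\Gamma_0\gtrsim m_0$. Since $w_k^2\lesssim x^{1.6\cdot0.83}$ and $1.6\cdot0.83<1.4$, we have
$$I_k(y)\subseteq W\cap L(z,4w_k^2)\qquad(y\in Y).$$

Let $k^*$ be the first index with $w_k^2\le\Gamma_0/16$. It exists because the last scale has $w_k^2\lesssim x^{0.96}$. For $y\in Y$, every point of $I_{k^*}(y)$ has gain at least $\Gamma_0/2$ from $z$. For $k<k^*$ we have $w_k^2\gtrsim x$, so Lemma 11 gives
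$$\operatorname{vol}\big(L(z,4w_k^2)\cap3\square_x(z)\big)\lesssim m_0w_k^6.\tag{4}$$

*The probe.* At stage $0$, the cube $\square_x(z)$ survives. At stage $k=1,\dots,k^*$, select each dyadic subcube $\square$ of side $x_k$ of a surviving cube, independently with probability $m_k/m_{k-1}$. For each selected $\square$, query an independent Poisson process of intensity $1/V_k$ on $5\square\cap W$. The cube survives if one of these points lies in $L(z,4w_k^2)$.

*Cost.* Stage $1$ has expected cost
$$O\Big(\frac{m_1}{m_0}\cdot\frac{\operatorname{vol}W}{V_1}\Big)\lesssim\frac{\operatorname{vol}W}{m_0\,x^{r\eta}}.$$
A given cube of side $x_k$ is selected with probability at most $m_k/m_0$. By (4), the expected number of survivors at a stage $1\le k<k^*$ is
$$\lesssim\frac{m_k}{m_0}\cdot\frac{m_0w_k^6}{V_k}\lesssim w_k\lesssim x_k^{0.8}.$$
At the next stage, each survivor has expected cost
$$O\Big(\frac{m_{k+1}}{m_k}\cdot\frac{x_k^5}{V_{k+1}}\Big)\lesssim\frac{x_k^4}{x_{k+1}^r}.$$
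The product is $\lesssim x^{(4.8-r)\eta+r/1000}\le x^{0.995}$ for both parameter pairs.

*Success.* In each cube of side $x_k$ that meets $Y$, fix a point $y\in Y$. Give all these cubes their selection coins and Poisson processes in advance. Call such a cube *good* if its coin selects it and its process meets $I_k(y)$. These events are independent and have probability at least $m_k/(2m_{k-1})$. By independent thinning, we may assume equality.

Let $\Sigma$ count the points of $Y$ whose cubes are good at all stages, and put $\pi_k=2^{-k}m_k/m_0$. Then $\mathbb E\Sigma=|Y|\pi_{k^*}$. Grouping pairs of points by the last stage at which they share a cube gives
$$\mathbb E\Sigma^2\le\sum_{k=0}^{k^*}|Y|\cdot2m_k\cdot\frac{\pi_{k^*}^2}{\pi_k}=O\big(|Y|\,m_0\,\pi_{k^*}^2\big),$$
because $k^*$ is bounded. Hence $\mathbb P(\Sigma>0)\ge(\mathbb E\Sigma)^2/\mathbb E\Sigma^2\gtrsim1$. On this event the probe queries a point of some $I_{k^*}(y)$, and earns reward at least $\Gamma_0/2$. ∎

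### B.3 The contradiction

Given a scale $x$ and $r\in\{3.49,3.63\}$, the *enumeration* from $z$ starts with the $3^5$ cubes of side $x$ in $3\square_x(z)$. It inspects the current cubes and subdivides the flagged ones, down to side $w_*\approx x^{r/5}$. Let $\nu(z)\ge1$ be the largest number of flagged cubes at any side length, and let $W$ be the union of the final flagged cubes. The enumeration costs $\lesssim\nu(z)$ queries, and
$$L(z,w_*^2)\cap3\square_x(z)\subseteq W,\qquad\operatorname{vol}W\lesssim\nu(z)\,x^r.$$

To prove $\mathrm{Fat}(r)$ at scale $x$, it suffices to show that every large set has a large subset on which $\nu(z)\gtrsim m_x$. Indeed, pigeonhole the side length $w\ge w_*$ at which the maximum occurs, and apply (F). The bound $w^5\lesssim x^4$ follows from $x\lesssim\nu(z)\le(3x/w)^5$.

**Step 1: $\mathrm{Fat}(3.49)$ holds at the bottom scales.** Take $z$ and a follower $y$ as in Lemma 10. Apply Lemma 12 at $y$ with $w\approx x^{0.499}$. This gives a set of volume $\gtrsim x^{3.493}$ in $3\square_x(z)$, all of whose points have gain from $z$ at least $\Gamma(z,y)-O(w^2)\gtrsim m_x$. In particular this set lies in $W$.

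Consider the probe that enumerates and then samples uniformly from $W$. It hits this set after $\lesssim\nu(z)$ expected queries. By (H), $\nu(z)\gtrsim m_x$.

**Step 2: $\mathrm{Fat}(3.63)$ holds at the middle scales.** Here $w_*^2$ has order $x^{1.452}$, so $W$ is admissible in Lemma 13. Consider the probe that enumerates and then runs the search with parameters $(3.49,\,0.755)$. For a large set of $z$, it earns reward $\gtrsim m_x$ with probability $\gtrsim1$. Its expected cost is
$$\lesssim\nu(z)+\frac{\nu(z)\,x^{3.63-3.49\cdot0.755}}{m_x}+x^{0.995}\lesssim\nu(z)+x^{0.995},$$
since $3.63-3.49\cdot0.755<1$. By (H) and $m_x\gtrsim x$, we get $\nu(z)\gtrsim m_x$.

**Step 3: the top scale.** Apply Lemma 13 at $x=x_*$, with parameters $(3.63,\,0.83)$ and $W=3\square_x(z)$. For some $z\in P$, the search earns reward $\gtrsim m_x\gtrsim x$ with probability $\gtrsim1$. Its expected cost is
$$\lesssim x^{4-3.63\cdot0.83}+x^{0.995}\lesssim x^{0.995}.$$
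By (H), $x\lesssim x^{0.995}$. This is false because $x\approx T^{1/10}$, and Lemma 9 follows. ∎
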